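\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\Met}{\mathrm{Met}}
\newcommand{\divf}{\operatorname{div}_f}
\newcommand{\og}{\overline g}
\newcommand{\RR}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
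\newcommand{\cZ}{\mathcal Z}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Local stability and stable manifolds of conical singularities of Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the initial metrics whose Ricci flow develops a singularity modeled on a given asymptotically conical shrinking soliton, in any dimension.
\begin{enumerate}
\item A strictly linearly stable soliton, such as the blowdown soliton of Feldman, Ilmanen and Knopf, is dynamically stable under the sole assumption of $C^0$ closeness on a compact set. No bound is required elsewhere. On a closed manifold, the corresponding set of initial metrics is $C^0$-open.
\item For an arbitrary soliton, of index $d$ and nullity $\nu$, this set is a union of real-analytic submanifolds of codimension $d+\nu$, and it is covered by countably many Lipschitz graphs of codimension $d$.
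\item If the soliton is connected and $\nu=0$, the set is an injectively immersed real-analytic submanifold of codimension exactly $d$.
\item The assumption $\nu=0$ cannot be dropped: there are counterexamples in dimension eight.
\end{enumerate}
The first result strengthens the stability theorem of Kim and Ozuch. The others extend it to unstable solitons and answer a question that they raised.
\end{abstract}

\maketitle

\section{Introduction}

Shrinking solitons are the fixed points of the rescaled Ricci flow, and they model its finite time singularities \cite{Per02,EMT11,Bam20}. Given one of them, one would like to describe the initial metrics that lead to it. Kim and Ozuch \cite[Theorem A]{KO26} recently treated the blowdown soliton of Feldman, Ilmanen and Knopf \cite{FIK03}. They showed that a closed Ricci flow develops this singularity if its initial metric is $C^{13}$-close to a large compact piece of the soliton and satisfies curvature and volume bounds everywhere else. They then asked whether, for an asymptotically conical shrinker with $d$ destabilizing modes besides scaling and diffeomorphisms, the corresponding initial data form a \emph{submanifold of codimension $d$}.

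In this article, we first remove from their theorem all derivative bounds and all conditions outside the compact piece. We then drop the stability of the soliton and answer their question. The answer is positive in the absence of neutral modes, and negative in general.

\subsection{Background and motivation}

\subsubsection{The blowdown soliton}
Naff and Ozuch \cite{NO25} proved that every nonnegative mode of the blowdown soliton comes from scaling or from a diffeomorphism. Shin \cite{Shin26} constructed, on the blow-up of any closed oriented four-manifold, a $C^{2,\alpha}$-open set of metrics that develop this singularity. The criterion of \cite{KO26} shows that the set of all metrics which develop it, with no secondary blowup of curvature, is $C^{14}$-open. That criterion also applies to the other strictly stable asymptotically conical shrinkers.

\subsubsection{General conical shrinkers}
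Stolarski \cite{Sto26} realized every asymptotically conical shrinker as a singularity model of a closed Ricci flow. His topological argument selects one flow in a finite-dimensional family, and does not describe the set of all such flows. Li, Yan and Zhang \cite{LYZ26} proved that asymptotically conical tangent flows are unique. Their theorem concerns a single flow, whereas we compare different flows, and we do not use it.

\subsubsection{Comparison with mean curvature flow}
Colding and Minicozzi \cite{CM19,CM21} described the dynamics of mean curvature flow near \emph{closed} shrinkers, including a no-return property. For asymptotically conical shrinkers, Ghosh \cite[Section 3.2]{Gho26} proposed reading the codimension of a singularity from the cokernel of a heat operator on weighted spaces. Section \ref{sec:linear} is in this spirit.

\subsection{Statement of the main results}

A \emph{conical shrinker} is a complete, smoothly asymptotically conical $(M^n,\og,f)$ with
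\[
\Ric+\nabla^2f=\tfrac12\og,\qquad \Scal+|\nabla f|^2=f .
\]
We allow $M$ to have finitely many components, none of them flat, in order to include simultaneous singular points. Set $\rho:=\sqrt{1+f}$ and $M_l:=\{\rho<l\}$.

The operator $L:=\Delta_f+2\Rm$ on $L^2_f:=L^2(S^2T^*M,e^{-f})$ has discrete spectrum. Let $V_+$ and $V_0$ be the spans of its eigentensors in $\ker\divf$ with positive and zero eigenvalue, respectively. The tensor $\Ric\in V_+$ accounts for scaling. The \emph{index} and \emph{nullity} of $M$ are
\[
d:=\dim V_+-1,\qquad \nu:=\dim V_0 .
\]
We call $M$ \emph{strictly stable} if $d=\nu=0$. The blowdown soliton is strictly stable, since by \cite{NO25} its nonnegative eigenspaces are spanned by $\Ric$ and eight bounded Hessians.

A metric $g$ on $N^n$ is \emph{$\delta$-modeled on $M$ over $U\subset N$} if there is an embedding $\phi\colon M_{1/\delta}\to N$ with
\[
\norm{\phi^*g-\og}_{C^2(M_{1/\delta})}\le\delta\qquad\text{and}\qquad |\Rm_g|\le\delta\ \text{ on }U\setminus\phi(M_{1/\delta}).
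\]
It is then also $\delta'$-modeled whenever $C\delta\le\delta'\le1/C$, where $C=C(M)$.

\subsubsection{Strong stability under $C^0$ perturbations}
A Ricci flow is \emph{admissible} if it is smooth, complete, and has bounded curvature on compact time intervals. No constant below depends on these bounds.

\begin{theoremx}\label{thm:A}
Let $M$ be a strictly stable conical shrinker. There is $\sigma>0$ such that, for every $\delta>0$ and every sufficiently large $\Gamma$, some $\epsilon>0$ has the following property. Let $(N^n,G(t))_{t\in[0,T_G)}$ be an admissible Ricci flow, and let $\iota\colon M_{100\Gamma}\to N$ be an embedding with
\begin{equation}\label{eq:hyp}
\norm{\iota^*G(0)-\og}_{C^0(M_{100\Gamma})}\le\epsilon .
\end{equation}
Set $U:=\iota(M_{4\Gamma})$. Then there is $T_*\ge T_G$ with $|T_*-1|\le\delta$ such that:
\begin{enumerate}
\item for $t\in[\delta,T_G)$, the metric $(T_*-t)^{-1}G(t)$ is $\delta(t)$-modeled on $M$ over $U$, with $\delta(t)\le\delta\,(T_*-t)^\sigma$;
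\item if $T_G<T_*$, the curvature is bounded on $U\times[0,T_G)$.
\end{enumerate}
\end{theoremx}

\noindent Thus a maximal flow develops a singularity modeled on $M$ at time $T_*$, unless a singularity outside $U$ has stopped it earlier. The exterior hypothesis of \cite[Theorem A]{KO26} rules out the second alternative by pseudolocality, so that theorem follows, with $C^0$ in place of $C^{13}$.

Now let $N^n$ be closed, let $\Met(N)$ be its space of smooth metrics, and let $T(G_0)$ be the first singular time of the flow $G(t)$ starting at $G_0$. We denote by $\cS(M)\subset\Met(N)$ the set of $G_0$ such that $T=T(G_0)<\infty$ and $(T-t)^{-1}G(t)$ is $\delta(t)$-modeled on $M$ over $N$, with $\delta(t)\to0$ as $t\nearrow T$. This says that the first singularity is modeled on $M$, with no secondary blowup.

\begin{corollary}\label{cor:open}
If $M$ is strictly stable, then $\cS(M)$ is $C^0$-open in $\Met(N)$.
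\end{corollary}

\subsubsection{The codimension of a conical singularity}
Fix $\alpha\in(0,1)$ and give $\Met(N)$ the $C^{2,\alpha}$ topology. An \emph{analytic submanifold of codimension $q$} is locally the zero set of a real-analytic map from a $C^{2,\alpha}$ ball to $\RR^q$ whose differential is surjective on smooth tensors. A \emph{Lipschitz graph of codimension $q$} is the graph of a Lipschitz map from a closed subspace of $C^{2,\alpha}(S^2T^*N)$ to a $q$-dimensional complement made of smooth tensors.

\begin{theoremx}\label{thm:B}
Let $M$ be any conical shrinker, with index $d$ and nullity $\nu$.
\begin{enumerate}
\item Each $G_0\in\cS(M)$ lies on an analytic submanifold $\Sigma(G_0)\subset\cS(M)$ of codimension $d+\nu$, along which the singular time is analytic.
\item Countably many Lipschitz graphs of codimension $d$ cover $\cS(M)$. They can be chosen to cover the sets $\cS(M')$ of all conical shrinkers $M'$ of index $d$ at once.
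\item If $\nu=0$, then $\cS(M)$ is the union of countably many of the $\Sigma(G_0)$.
\item If $\nu=0$ and $M$ is connected, then $\{(G_0,T(G_0)):G_0\in\cS(M)\}$ is an embedded analytic submanifold of $\Met(N)\times\RR$ of codimension $d+1$. Its projection exhibits $\cS(M)$ as an injectively immersed analytic submanifold of codimension $d$.
\end{enumerate}
\end{theoremx}

\noindent For example, the metrics on a closed four-manifold whose first singularity consists of exactly $k$ simultaneous blowdowns form a countable union of analytic submanifolds of codimension $k-1$.

\begin{theoremx}\label{thm:C}
There are a connected conical shrinker $M^8$ and a closed manifold $N^8$ such that $\cS(M)$ is nonempty and contains no submanifold whose codimension is the index of $M$.
\end{theoremx}

\noindent Here a submanifold of codimension $d$ may be as rough as a continuous graph over a nonempty open subset of a closed subspace of codimension $d$ in $C^\infty(S^2T^*N)$.

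\begin{remark}
When $\nu>0$, we bound the codimension between $d$ and $d+\nu$ but do not determine it. In particular, we do not decide the stability of shrinkers with $d=0<\nu$. In Theorem \ref{thm:B}(4), we do not exclude that a metric of $\cS(M)$ is a limit of others whose singular times are much larger. This is why $\cS(M)$ itself is only said to be immersed.
\end{remark}

\subsection{Strategy of the proof}

For Theorem \ref{thm:A}, we replace the global gauge and the Wa\.zewski argument of \cite{KO26} with a decay iteration, of the kind used in the regularity theory of minimal surfaces. Closeness is measured on $M_{1/\epsilon}$ against the slowly growing weight $\epsilon\rho^a$. As in \cite{KO26,Shin26}, the nonnegative modes are removed by adjusting the scale and the identification. The weighted distance is then halved at a smaller scale. As in \cite{CS21,KO26}, pseudolocality protects the regions left behind. The gauge is local and is built from $C^0$ data by the extension scheme of Hochard \cite{Hoc16} and Simon--Topping \cite{ST21}, which Lee \cite{Lee25} adapted to harmonic map heat flow.

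For Theorem \ref{thm:B}, we linearize along the given singular flow rather than along the soliton, so that no rate of convergence is needed. A finite-rank correction of the DeTurck vector field suppresses the unstable gauge modes (Section \ref{sec:linear}), and the implicit function theorem produces $\Sigma(G_0)$ (Section \ref{sec:stable}). The converse is harder, because a flow that converges geometrically might still drift away in our gauge. Section \ref{sec:exit} excludes this, by a slice lemma and by Perelman's entropy. Theorem \ref{thm:C} follows from the countability in Theorem \ref{thm:B}(2) and the existence of uncountably many conical shrinkers.

\section{Weighted Spectral Analysis}\label{sec:spectral}

A metric has \emph{bounded geometry at scale $r$} if $|\nabla^j\Rm|\le C_jr^{-2-j}$ for all $j$ and its injectivity radius is at least $cr$. The metric $\og$ has bounded geometry at scale $\rho$, and $\Scal>0$. Fix a set $\mathbf o$ consisting of one point of maximal curvature in each component. Then $\rho$ is comparable to $1+\operatorname{dist}(\mathbf o,\cdot)$. Since the curvature decays, the isometry group of $M$ is compact. It preserves $f$, because no component splits off a line.

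\subsection{The self-similar flow}
For $t<1$, put $\tau=-\log(1-t)$, let $\Psi_t$ be the time-$\tau$ flow of $\nabla f$, and set
\[
\og_t:=(1-t)\Psi_t^*\og,\qquad \rho_t:=\sqrt{1-t}\;\rho\circ\Psi_t\ \ge\sqrt{1-t}.
\]
Then $\og_t$ is a Ricci flow and $\partial_t\rho_t^2=-1-\Scal_{\og}\circ\Psi_t$. Hence
\begin{equation}\label{eq:rho}
\rho^2-C\le\rho_t^2\le\rho^2\qquad(0\le t<1),
\end{equation}
and, with respect to $\og_t$, the function $r=\rho_t$ satisfies
\begin{equation}\label{eq:scale}
|\nabla r|+r|\nabla^2r|+r|\partial_tr|+r^2|\Rm|\le C_0 .
\end{equation}

\begin{lemma}\label{lem:barrier}
Let $r>0$ satisfy \eqref{eq:scale} for some family of metrics, and let $g$ be within a factor $2$ of that family. Given $K$, there is $A=A(n,C_0,K)$ such that for $|b|\le1$ the function $B_b:=r^b-A(1-t)r^{b-2}$ satisfies
\[
\tfrac12r^b\le B_b\le r^b,\qquad(\partial_t-g^{ij}\nabla_i\nabla_j-Kr^{-2})B_b\ge r^{b-2}\qquad\text{on }\{r^2\ge2A(1-t)\}.
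\]
\end{lemma}

\begin{proof}
Differentiating the factor $1-t$ gives $Ar^{b-2}$. All other terms are bounded by $Cr^{b-2}(1+A(1-t)r^{-2})\le2Cr^{b-2}$, with $C$ independent of $A$.
\end{proof}

\subsection{The nonnegative modes}
For the discreteness of the spectrum of $L$, see \cite[Theorem 2.18]{Sto26}. Let $\gamma$ be the smallest absolute value of a nonzero eigenvalue, and fix
\[
0<a<\min\{1/2,\,2\gamma\}.
\]
Let $V$ be the sum of the nonnegative eigenspaces and $P$ the orthogonal projection onto $V$. Tensors defined on a subset of $M$ are extended by zero before $P$ is applied. Since $\divf L=(\Delta_f+\frac12)\divf$ (see \cite{CM25}), the space $V_e:=V\cap\ker\divf$ is $L$-invariant and equals $V_+\oplus V_0$. Let $V_g$ be its orthogonal complement in $V$, and let $P_e$, $P_g$ be the corresponding projections.

Integrating by parts, an element of $V$ is orthogonal to $\cL_Z\og$ for all compactly supported $Z$ exactly when it lies in $V_e$. We may therefore fix linear maps
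\begin{equation}\label{eq:ZE}
Z_0\colon V_g\to C_c^\infty(TM),\quad E_0\colon V\to C^\infty_c(S^2T^*M),\qquad P\cL_{Z_0v}\og=v,\quad PE_0v=v .
\end{equation}

Let $\Delta_L$ be the Lichnerowicz Laplacian. If $\partial_th=\Delta_Lh+F$ along $\og_t$, then $\hat h(\tau):=(1-t)^{-1}(\Psi_t^{-1})^*h(t)$ solves $\partial_\tau\hat h=L\hat h+\hat F$, where $\hat F:=(\Psi_t^{-1})^*F$. If $\hat h$ and $\hat F$ grow at most polynomially, locally uniformly in time, then
\begin{equation}\label{eq:duhamel}
\hat h(\tau)=e^{(\tau-\tau_0)L}\hat h(\tau_0)+\int_{\tau_0}^\tau e^{(\tau-\tau')L}\hat F(\tau')\,d\tau'\qquad\text{in }L^2_f .
\end{equation}
To see this, test the equation against $\chi(f/l)v$, with $v$ an eigentensor and $\chi$ a cutoff, and let $l\to\infty$. The errors tend to zero because $\Delta_f[\chi(f/l)]$ and $\nabla[\chi(f/l)]$ are uniformly bounded and $v,\nabla v\in L^2_f$.

\subsection{Essential modes change the geometry}
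We use the following consequence of the Arzel\`a--Ascoli theorem several times.

\begin{lemma}\label{lem:isom}
Let $g_i\to g$ and $g_i'\to g'$ in $C^2_{\rm loc}(M)$, with $g$ and $g'$ complete. Let $\Phi_i$ be embeddings into $M$, defined on an exhaustion of $M$, with $\Phi_i^*g_i'=g_i$ and with $\Phi_i(\mathbf o)$ in a fixed compact set. Then $\Phi_i$ subconverges to an isometry $(M,g)\to(M,g')$, smoothly if the metrics converge smoothly.
\end{lemma}

\begin{proof}
A subsequence converges to an injective local isometry. By completeness it maps components onto components. There are finitely many of them, so it is bijective.
\end{proof}

\begin{lemma}[Slice lemma]\label{lem:slice}
For every $c>0$ there is $\eta>0$ with the following property. If $h$ is smooth, $0<\norm h_{C^2(M)}\le\eta$ and $|P_eh|\ge c\norm h_{C^2(M)}$, then $\og+h$ is not isometric to $\og$.
\end{lemma}

\begin{proof}
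Otherwise there are such tensors with $\og+h_i=\Phi_i^*\og$ and $\eta_i:=\norm{h_i}_{C^2}\to0$. The curvature of $\og$ at $\Phi_i(\mathbf o)$ is bounded below, so $\Phi_i$ subconverges to an isometry by Lemma \ref{lem:isom}. Compose $\Phi_i$ on the left with the isometry that minimizes the distance $\sigma_i$ between its $1$-jet at $\mathbf o$ and that of the identity. Then $\sigma_i\to0$.

The Hessian $\nabla d\Phi_i$ is $d\Phi_i$ applied to the difference of the connections of $\og+h_i$ and $\og$, so it is $O(\eta_i)$ in $C^1$. Integrating along geodesics from $\mathbf o$, we get $\Phi_i=\exp X_i$ with $\norm{X_i}_{C^3(K)}\le C_K(\sigma_i+\eta_i)$ on each compact set $K$. If $\eta_i/\sigma_i\to0$ along a subsequence, then $X_i/\sigma_i$ subconverges to a Killing field. Composing $\Phi_i$ with its flow at time $-\sigma_i$ reduces the distance of the jets to $o(\sigma_i)$, contradicting minimality.

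Hence $\sigma_i\le C\eta_i$. Along a subsequence, $X_i/\eta_i\to X$ and $h_i/\eta_i\to\cL_X\og$ locally, with $|P_e\cL_X\og|\ge c$ by dominated convergence. Since $\nabla\cL_X\og$ is bounded, $|\nabla^2X|\le C(1+|X|)$, so $X$ grows at most exponentially. We can thus integrate by parts against $e^{-f}$ and obtain $P_e\cL_X\og=0$, a contradiction.
\end{proof}

\section{A Local Harmonic Map Heat Flow Gauge}\label{sec:gauge}

Given a background Ricci flow $\beta_t$, the Ricci--DeTurck flow is
\[
\partial_tg=-2\Ric_g+\cL_Wg,\qquad W^k=g^{ij}(\Gamma_g-\Gamma_\beta)^k_{ij}.
\]
If $G$ is a Ricci flow and $\phi_t^{-1}$ solves the harmonic map heat flow from $G(t)$ to $\beta_t$, then $g=\phi_t^*G(t)$ is such a flow and $\partial_t\phi_t=d\phi_t(W)$. The difference $h=g-\beta$ satisfies
\begin{equation}\label{eq:rdt}
\partial_th=\Delta_Lh+Q(h),\qquad Q(h)=h*\nabla^2h+\nabla h*\nabla h+\Rm_\beta*h*h ,
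\end{equation}
with coefficients analytic in $h$. When $|h|$ is below a dimensional constant, the gradient terms can be absorbed and
\begin{equation}\label{eq:sub}
(\partial_t-g^{ij}\nabla_i\nabla_j)|h|^2\le C_n|\Rm_\beta||h|^2 .
\end{equation}
Pseudolocality and the interior estimates for \eqref{eq:rdt} are recalled in Appendix \ref{app:pseudo}.

In this section, $(Y^n,\beta_t)_{t\in[0,t_1]}$ is any complete Ricci flow with bounded geometry at scale $1$, and $C$ depends only on it. Distances refer to $\beta_0$, and $\Omega^l:=\{x\in\Omega:\operatorname{dist}(x,Y\setminus\Omega)>l\}$.

If $h$ is a solution on $\overline B(x,D)\times[0,s]$ that is small enough for \eqref{eq:sub} to hold, then
\begin{equation}\label{eq:local}
|h|^2(x,t)\le C\big(\sup|h(0)|^2+e^{-D/\sqrt s}\big)\qquad(0\le t\le s).
\end{equation}
Indeed, let $\tilde d$ be a smoothing of $\operatorname{dist}(x,\cdot)$ with error at most $\sqrt s$ and with $|\nabla\tilde d|+\sqrt s|\nabla^2\tilde d|\le C$. Then $e^{Ct}\sup|h(0)|^2+\exp\big((\tilde d-D)/\sqrt s+C(1+t/s)\big)$ is a supersolution of \eqref{eq:sub} that dominates $|h|^2$ on the parabolic boundary.

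\begin{proposition}\label{prop:gauge}
For every small $\eta>0$ there are $\eta'>0$ and $\Lambda$ with the following property. Let $G$ be an admissible flow on $N^n\times[0,T_G)$, let $\Omega\subset Y$ be open and relatively compact, and let $\phi\colon\Omega\to N$ be an embedding with $|\phi^*G(0)-\beta_0|\le\eta'$. Then there are embeddings $\phi_t\colon\Omega^\Lambda\to N$, for $t\in[0,t_1]\cap[0,T_G)$, such that $\phi_0=\phi$ and $\phi_t^*G(t)=\beta_t+h$ is a Ricci--DeTurck flow with $|h|\le\eta$. Moreover, $\phi(x)\in\phi_t(B(x,1))$ for $x\in\Omega^{\Lambda+2}$.
\end{proposition}

\begin{proof}
\textbf{Step 1: a short time.} Take a cutoff $\chi$ supported in $\Omega$ and equal to $1$ on $\Omega^{1/2}$. Solve the harmonic map heat flow $F_t\colon Y\to Y$ from $\chi\phi^*G(t)+(1-\chi)\beta_t$ to $\beta_t$, with $F_0=\mathrm{Id}$. If $\eta'<\eta$, then $\phi_t=\phi\circ F_t^{-1}$ gives a Ricci--DeTurck flow with $|h|\le\eta$ on $\Omega^1\times[0,s]$, for some $s>0$ that depends on $G$.

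\textbf{Step 2: extension.} We find $D$ and $\varsigma>0$, independent of $G$ and $s$, such that any such family on $\Omega^l\times[0,s]$ extends to $\Omega^{l+(D+4)\sqrt s}\times[0,(1+\varsigma)s]$, within the allowed range of times.

By \eqref{eq:local}, $|h|\le\eta_1:=C(\eta'+e^{-D/2})$ on $\Omega^{l+D\sqrt s}\times[0,s]$. The interior estimates give $s^{j/2}|\nabla^jh(s)|\le C\eta_1$ on $\Omega^{l+(D+1)\sqrt s}$ for $j\le10$. Hence pseudolocality applies to $G$ at time $s$ and scale $c\sqrt s$. Together with Shi's estimates, in the form that uses initial bounds on derivatives of curvature, it bounds $s^{1+j/2}|\nabla^j\Rm_{G(t)}|$ for $j\le8$ on $\phi_s(\Omega^{l+(D+2)\sqrt s})\times[s,(1+c)s]$. Integrating the Ricci flow equation, we get for $\varsigma\le c$
\[
s^{j/2}|\nabla^j(\phi_s^*G(t)-\beta_t)|\le C(\eta_1+\varsigma)\quad\text{on }\Omega^{l+(D+2)\sqrt s}\times[s,(1+\varsigma)s],\quad j\le5,
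\]
with scale-invariant bounds on the time derivatives.

Interpolate between $\phi_s^*G(t)$ and $\beta_t$ with a cutoff at scale $\sqrt s$ that is supported in this region and equals $1$ on $\Omega^{l+(D+3)\sqrt s}$. This gives a family $\tilde G(t)$ on all of $Y$. Write the harmonic map heat flow from $\tilde G(t)$ to $\beta_t$, with $F_s=\mathrm{Id}$, as $F_t=\exp X_t$. After rescaling by $s^{-1}$, this is a semilinear parabolic system for $X$, on a background of uniformly bounded geometry, whose source has parabolic $C^\alpha$ norm at most $C(\eta_1+\sqrt\varsigma)$. Schauder estimates and the contraction principle give a solution with $\norm X_{C^{2,\alpha}}\le C(\eta_1+\sqrt\varsigma)$.

So $F_t$ is a diffeomorphism, and $\phi_t:=\phi_s\circ F_t^{-1}$ continues the family on $\Omega^{l+(D+4)\sqrt s}$ with $|h|\le C(\eta_1+\sqrt\varsigma)$. This is at most $\eta$ if $D$ is large and $\varsigma,\eta'$ are small. The family is smooth across $t=s$ by parabolic regularity.

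\textbf{Step 3: iteration.} The times grow geometrically, so the total loss of radius is at most $1+C(\varsigma)(D+4)\sqrt{t_1}=:\Lambda$, whatever the first time was. Finally, $\phi_t^{-1}(\phi(x))$ moves with velocity $-W$, and $|W|\le C\eta/\sqrt t$ by the interior estimates. Its displacement is at most $C\eta<1$.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

In this section $M$ is strictly stable and $G$ is admissible.

\begin{definition}
A triple $(t_0,s,\phi)$ is an \emph{$\epsilon$-chart} if $\phi\colon M_{1/\epsilon}\to N$ is an embedding and
\[
\sum_{j\le3}|\nabla^j(s^{-1}\phi^*G(t_0)-\og)|\le\epsilon\rho^a\qquad\text{on }M_{1/\epsilon}.
\]
\end{definition}

\begin{proposition}[Improvement of charts]\label{prop:step}
There are $\theta\in(0,1/100)$, $C$ and $\epsilon_*>0$ with the following property. If $(t_0,s,\phi)$ is an $\epsilon$-chart and $\epsilon\le\epsilon_*$, then there are $s'$ with $|s'/s-1|\le C\epsilon$ and embeddings $\phi_t\colon M_{1/(4\epsilon)}\to N$, defined for those $t\in[0,1-\theta]$ with $t_0+s't<T_G$, such that:
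\begin{enumerate}
\item $h(t):=(s')^{-1}\phi_t^*G(t_0+s't)-\og_t$ satisfies $\norm{h(t)}_{C^2}\le C\epsilon^{1-a}$;
\item $\phi(M_l)\subset\phi_t(M_{l+2})$ for $l\le1/(5\epsilon)$;
\item if $t_0+(1-\theta)s'<T_G$, then $\big(t_0+(1-\theta)s',\ \theta s',\ \phi_{1-\theta}\circ\Psi_{1-\theta}^{-1}\big)$ is an $\epsilon/2$-chart.
\end{enumerate}
\end{proposition}

\begin{proof}
The constants $C_1,\dots,C_4$ below do not depend on $\theta$, and $\epsilon$ is small depending on $\theta$.

\textbf{Step 1: removing the nonnegative modes.} We have $V_e=\RR\,\Ric$ and $\langle\og,\Ric\rangle_{L^2_f}>0$. By \eqref{eq:ZE}, there are $\lambda\in\RR$ and $v\in V_g$ of size $O(\epsilon)$ with
\[
P(\lambda\og+\cL_{Z_0v}\og)=-P(s^{-1}\phi^*G(t_0)-\og).
\]
Let $s'=s/(1+\lambda)$, and let $\phi_0$ be $\phi$ composed with the time-one flow of $Z_0v$. Then
\begin{equation}\label{eq:start}
\sum_{j\le3}|\nabla^jh(0)|\le C_1\epsilon\rho^a\ \text{ on }M_{1/\epsilon},\qquad |Ph(0)|=O(\epsilon^2).
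\end{equation}
In particular $|h(0)|\le C_1\epsilon^{1-a}$. Proposition \ref{prop:gauge}, applied to $\og_t$ on $[0,1-\theta]$, gives $\phi_t$ on the closure of $M_{2/(3\epsilon)}$, and it gives (2).

\textbf{Step 2: a rough bound.} For large $C_\theta$, the functions
\[
\zeta:=\exp\big(\rho_t-\tfrac2{3\epsilon}+C_\theta(1+t)\big)\qquad\text{and}\qquad e^{C_\theta t}\rho_t^{2a}
\]
are supersolutions of \eqref{eq:sub}, and $\zeta\ge1$ on the lateral boundary. On $M_{1/(2\epsilon)}$ we have $\zeta\le\epsilon^2\rho_t^{2a}$. The maximum principle gives $|h|\le C_\theta\epsilon\rho^a$ on $M_{1/(2\epsilon)}$. By the interior estimates, the local parabolic $C^{2,\alpha}$ norms of $h$ obey the same bound on $M_{1/(4\epsilon)}$, down to $t=0$. This proves (1).

\textbf{Step 3: the core.} Let $A$ be given by Lemma \ref{lem:barrier} for $r=\rho_t$ and $K=C_nC_0$. Along any sequence with $\epsilon\to0$ and $\theta$ fixed, Step 2 shows that $h/\epsilon$ subconverges, locally uniformly, to a solution $h_\infty$ of $\partial_th_\infty=\Delta_Lh_\infty$ of polynomial growth. By \eqref{eq:start}, $|h_\infty(0)|\le C_1\rho^a$ and $Ph_\infty(0)=0$. By \eqref{eq:duhamel}, $\norm{\hat h_\infty(\tau)}_{L^2_f}\le Ce^{-\gamma\tau}$. Local parabolic estimates then give $|\hat h_\infty|\le Ce^{-\gamma\tau}$ on $\{\rho^2\le2A\}$, with $C$ independent of $\theta$ and of the sequence. As $\gamma>a/2$, we conclude that for small $\epsilon$,
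\[
|h|\le C_2\epsilon(1-t)^{a/2}\qquad\text{on }\{\rho_t^2\le2A(1-t)\}.
\]

\textbf{Step 4: the conical region.} On $\{\rho_t^2\ge2A(1-t)\}$, compare $|h|^2$ with the supersolution $2(C_1^2+C_2^2)\epsilon^2B_{2a}+\zeta$. The comparison holds on the parabolic boundary by \eqref{eq:start} and Step 3. Therefore
\[
|h|\le C_3\epsilon\rho_t^a\qquad\text{on }M_{1/(2\epsilon)}.
\]
Apply the interior estimates at time $1-\theta$ and scale $\sqrt\theta$. In self-similar variables, they give
\[
\sum_{j\le3}|\nabla^j\hat h|\le C_4\theta^{a/2}\epsilon\rho^a\qquad\text{on }\Psi_{1-\theta}(M_{1/(4\epsilon)}).
\]
This set contains $M_{2/\epsilon}$ by \eqref{eq:rho}. Choosing $\theta$ with $C_4\theta^{a/2}\le1/2$ proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Set $\epsilon_k:=2^{-k}/(20\Gamma)$.

\textbf{Step 1: the first chart.} Apply Proposition \ref{prop:gauge} to $\iota$ and to $\og_t$ on $[0,1/2]$. By \eqref{eq:local} and the interior estimates,
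\[
\norm{h(t)}_{C^3(M_{20\Gamma})}\le Ct^{-3/2}\big(\epsilon+e^{-1/\sqrt t}\big).
\]
Choose $t_0\le\delta$ small, and then $\epsilon$ small. If $T_G\le t_0$, this estimate bounds the curvature on $U$ near $T_G$, and the theorem holds with $T_*=1$. Otherwise we obtain an $\epsilon_0$-chart $(t_0,1-t_0,\phi^0)$, where $\phi^0=\phi_{t_0}\circ\Psi_{t_0}^{-1}$, with $U\subset\phi^0(M_{5\Gamma})=\phi^0(M_{1/(4\epsilon_0)})$.

\textbf{Step 2: the time $T_*$.} Proposition \ref{prop:step} yields $\epsilon_k$-charts $(t_k,s_k,\phi^k)$ as long as $t_k<T_G$, and $s_k$ is comparable to $\theta^k$. The numbers $T_k:=t_k+s_k$ satisfy $T_0=1$, $T_{k+1}=t_k+s_k'$ and $|T_{k+1}-T_k|\le C\epsilon_ks_k$.

If the process never stops, let $T_*:=\lim T_k=\lim t_k$. The curvature at time $t_k$ is unbounded as $k\to\infty$, so $T_G=T_*$. If the $k$th chart is the last one, let $T_*:=T_{k+1}>T_G$. In both cases, $|T_*-T_k|\le C\epsilon_ks_k$ for every chart. In particular $|T_*-1|\le C/\Gamma$.

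\textbf{Step 3: the points left behind.} Let $l_k:=\sqrt\theta/(8\epsilon_k)$. By Proposition \ref{prop:step}(2) and \eqref{eq:rho},
\[
\phi^k(M_{l_k})\subset\phi^{k+1}(M_{1/(4\epsilon_{k+1})}).
\]
At a point of $\phi^k(M_{1/(4\epsilon_k)}\setminus M_{l_k})$, pseudolocality applies at time $t_k$ with $r_0^2=cs_k\epsilon_k^{a-1}$. Since $T_G-t_k\le2s_k$, it gives $|\Rm|\le C\epsilon_k^{1-a}/s_k$ at that point on all of $[t_k,T_G)$. This bound increases with $k$. By induction,
\[
|\Rm|\le C\epsilon_k^{1-a}/s_k\qquad\text{on }\big(U\setminus\phi^k(M_{l_k})\big)\times[t_k,T_G).
\]

\textbf{Step 4: conclusion.} Let $t=t_k+s_k't'<T_G$ with $t'\in[0,1-\theta]$. Then $T_*-t=s_k'(1-t')(1+O(\epsilon_k))$. By Proposition \ref{prop:step}(1)--(2) and Step 3, the embedding $\phi^k_{t'}\circ\Psi_{t'}^{-1}$ shows that $(T_*-t)^{-1}G(t)$ is $C\epsilon_k^{1-a}$-modeled on $M$ over $U$. Define $\sigma$ by $\theta^\sigma=2^{a-1}$. Then $\epsilon_k^{1-a}\le C\Gamma^{a-1}(T_*-t)^\sigma$, and both assertions follow for large $\Gamma$.
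\end{proof}

\section{Linear Theory along a Singular Flow}\label{sec:linear}

From now on $M$ is an arbitrary conical shrinker and $N$ is closed. In Sections \ref{sec:linear}--\ref{sec:exit}, we fix $G_0\in\cS(M)$ with $T(G_0)=1$, and constants may depend on its flow $G$. We now write $t_k:=1-4^{-k}$. Given embeddings $\phi_k$ of domains of $M$ into $N$ and a family of $2$-tensors $h$ on $N$, set
\[
h^{(k)}(t):=4^k\phi_k^*h\big(1-4^{-k}(1-t)\big).
\]

\subsection{Charts and the curvature scale}

\begin{lemma}\label{lem:charts}
There are $k_1$, radii $l_k\to\infty$, embeddings $\phi_k\colon M_{l_k}\to N$ for $k\ge k_1$, and a bounded smooth function $r$ on $N\times[t_{k_1},1)$ such that:
\begin{enumerate}
\item $G^{(k)}\to\og_t$ in $C^\infty_{\rm loc}(M\times(-\infty,1))$, and $\phi_k^{-1}\circ\phi_{k+1}\to\Psi_{3/4}^{-1}$ in $C^\infty_{\rm loc}$;
\item $r\ge c\sqrt{1-t}$, $r$ satisfies \eqref{eq:scale}, and $G$ has bounded geometry at scale $r$;
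\item for $t\in[t_k,t_{k+1}]$, we have $r(\phi_k(\cdot),t)\le C2^{-k}\rho$;
\item for each $\Lambda$ there is $l$ such that $\{r(\cdot,t)\le\Lambda2^{-k}\}\subset\phi_k(M_l)$ for $t\in[t_k,t_{k+1}]$ and all large $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the definition of $\cS(M)$, $|\Rm|\le C/(1-t)$. Shi's estimates and the compactness theorem \cite{Ham95} provide embeddings with $G^{(k)}(0)\to\og$ smoothly. Every limit of the flows $G^{(k)}$ is complete with bounded curvature on compact time intervals, so it equals $\og_t$ by forward and backward uniqueness \cite{CZ06,Kot10}.

The flow is noncollapsed \cite{Per02} and has no secondary blowup. By pseudolocality, for each $\kappa>0$ there is $l(\kappa)$ such that, for large $k$,
\begin{equation}\label{eq:outside}
|\Rm|\le\kappa4^k\qquad\text{on }\big(N\setminus\phi_k(M_{l(\kappa)})\big)\times[t_k,1).
\end{equation}
In particular $\phi_k^{-1}\phi_{k+1}(\mathbf o)$ stays in a compact set. By Lemma \ref{lem:isom}, the maps $\Psi_{3/4}\circ\phi_k^{-1}\circ\phi_{k+1}$ approach the isometry group of $M$. This group is compact and commutes with $\Psi_{3/4}$. Composing the $\phi_k$ successively with isometries gives (1). We let $l_k$ grow so slowly that $|G^{(k)}(0)-\og|\le1/2$ on $M_{l_k}$.

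By \eqref{eq:rho}, we can fix $l\ge2l(1)$ with $\Psi_{3/4}^{-1}(\overline{M_{3l/2}})\subset M_l$. Let $\chi$ be a cutoff equal to $1$ on $M_l$ and supported in $M_{3l/2}$. Put $\chi_k=\chi\circ\phi_k^{-1}$ and $K_k=\phi_k(M_{3l/2})$. If $k_1$ is large, then $\chi_k=1$ on $K_{k+1}$ for all $k\ge k_1$. Let $\psi_k(t)$ be rescalings of a fixed smooth function, increasing from $0$ to $1$ on $[t_k,t_{k+1}]$ and constant elsewhere. Define
\[
r^2:=\sum_{k\ge k_1}4^{-k}(1-\psi_k\chi_k).
\]
With $K_{k_1-1}:=N$, the function $r^2$ is comparable to $\max\{4^{-k},1-t\}$ on $K_k\setminus K_{k+1}$, and to $1-t$ on $\bigcap K_k$. The Type I bound, \eqref{eq:outside}, Shi's estimates and noncollapsing give bounded geometry at scale $r$. Hence the derivatives of $\chi_k$ remain bounded at scale $2^{-k}$ for all $t\ge t_k$. Wherever the $k$th summand is not locally constant, $r$ is comparable to $2^{-k}$. This proves (2).

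Property (3) follows by integrating \eqref{eq:scale} from $K_k\times\{t_k\}$. For (4), the set in question lies in $K_{k-m}$ for some $m=m(\Lambda)$, and we apply (1).
\end{proof}

The rest of this section uses only the conclusions of Lemma \ref{lem:charts} and the bounds $|\nabla^j\partial_tG|\le C_jr^{-2-j}$.

\subsection{Weighted estimates}
Let $b\in\{-a,0,a\}$ and let $I$ be a time interval. Consider the cylinders
\[
\mathcal Q(p,t):=B_{G(t)}(p,cr)\times\big(I\cap[t-c^2r^2,t]\big),\qquad r=r(p,t),
\]
with $c$ so small that $r$ varies by at most a factor $2$ on each. Using parabolic H\"older norms made scale-invariant at scale $r$, define
\[
\norm h_{X_b(I)}:=\sup_{p,t}r^{-b}\norm h_{C^{2,\alpha}(\mathcal Q(p,t))},\qquad\norm F_{Y_b(I)}:=\sup_{p,t}r^{2-b}\norm F_{C^\alpha(\mathcal Q(p,t))}.
\]
Let $|\cdot|_b$ be the corresponding weighted $C^{2,\alpha}$ norm on a time slice. Since $r$ is bounded, $X_a\subset X_0\subset X_{-a}$. We measure the nonnegative modes by
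\[
\Pi_kh:=P\big(h^{(k)}(0)\big)\in V .
\]
By Lemma \ref{lem:charts}(2)--(3), $2^{bk}|h^{(k)}(0)|\le C\rho^a|h(t_k)|_b$. Thus $2^{bk}|\Pi_kh|\le C|h(t_k)|_b$, and $\Pi_k$ passes to rescaled limits by dominated convergence.

\begin{lemma}\label{lem:apriori}
There is $C$ such that, on every interval $[t_{k_0},t_m]$ with $k_1\le k_0<m$,
\[
\norm h_{X_b}\le C\Big(|h(t_{k_0})|_b+\norm{(\partial_t-\Delta_L)h}_{Y_b}+\max_{k_0\le k\le m}2^{bk}|\Pi_kh|\Big).
\]
\end{lemma}

\begin{proof}
Let $F=(\partial_t-\Delta_L)h$ and $D=|h(t_{k_0})|_b+\norm F_{Y_b}$. Kato's inequality gives $(\partial_t-\Delta)|h|\le Kr^{-2}|h|+|F|$. Comparison with a multiple of $B_b$, followed by Schauder estimates, yields
\begin{equation}\label{eq:core}
\norm h_{X_b}\le C\Big(D+\sup_{\{r^2\le2A(1-t)\}}r^{-b}|h|\Big).
\end{equation}
Since $r^{-2}\le C/(1-t)$, the maximum principle on all of $N$ also gives
\begin{equation}\label{eq:crude}
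r^{-b}|h|\le CD\Big(\frac{1-t_{k_0}}{1-t}\Big)^{C}.
\end{equation}

Suppose the lemma fails. Then there are $h_i$, on intervals starting at $t_{k_{0,i}}$, with $\norm{h_i}_{X_b}=1$ and with right-hand sides tending to zero. By \eqref{eq:core}, $r^{-b}|h_i|\ge c$ at some point of $\{r^2\le2A(1-t)\}$, at a time in $[t_{j_i},t_{j_i+1}]$, say. By \eqref{eq:crude}, $j_i-k_{0,i}\to\infty$.

By Lemma \ref{lem:charts}, the tensors $2^{bj_i}h_i^{(j_i)}$ subconverge to a nonzero ancient solution of $\partial_th=\Delta_Lh$ along $\og_t$. It satisfies $|\hat h(\tau)|\le Ce^{-b\tau/2}\rho^a$, and $P\hat h(\tau_j)=0$ at the times $\tau_j=-j\log4$, $j\ge0$. By \eqref{eq:duhamel},
\[
\norm{\hat h(\tau)}_{L^2_f}\le Ce^{-\gamma(\tau-\tau_j)}e^{-b\tau_j/2}\to0\qquad(j\to\infty),
\]
because $b<2\gamma$. This is a contradiction.
\end{proof}

\subsection{Suppressing the gauge modes}
Fix $\psi\in C_c^\infty(0,\log4)$ with $\int\psi=1$. For $v\in V$ and $t\in[0,3/4]$, define a compactly supported vector field $Z(v,t)$ on $M$ by
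\[
(1-t)(\Psi_t)_*Z(v,t)=-\psi(\tau)\,Z_0(e^{\tau L}P_gv).
\]
By \eqref{eq:ZE} and \eqref{eq:duhamel}, a solution of $\partial_th=\Delta_Lh+\cL_{Z(Ph(0),t)}\og_t$ of polynomial growth satisfies
\begin{equation}\label{eq:model}
P\hat h(\log4)=\mathbf A\,P\hat h(0),\qquad\mathbf A:=4^LP_e .
\end{equation}
Given a large $k_0$, we transplant this to $N$. Set $\cZ[h]=0$ for $t\le t_{k_0}$, and
\[
\cZ[h](t):=4^k(\phi_k)_*Z\big(\Pi_kh,\,1-4^k(1-t)\big)\qquad\text{for }t\in[t_k,t_{k+1}],\ k\ge k_0 .
\]
This vector field is smooth, and on $[t_k,t_{k+1}]$ it depends only on $h(t_k)$. The Cauchy problem for
\[
\cD h:=\partial_th-\Delta_Lh-\cL_{\cZ[h]}G
\]
is therefore uniquely solvable, one interval at a time. Since $\norm{\cL_{\cZ[h]}G}_{Y_b}\le C\max_k2^{bk}|\Pi_kh|$, Lemma \ref{lem:apriori} also holds with $\cD$ in place of $\partial_t-\Delta_L$.

\begin{lemma}\label{lem:rec}
There is $C$ such that for every $\kappa>0$, if $k\ge k_0$ is large enough, then
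\[
2^{bk}|\Pi_{k+1}h-\mathbf A\Pi_kh|\le\kappa\norm h_{X_b[t_k,t_{k+1}]}+C\norm{\cD h}_{Y_b[t_k,t_{k+1}]}.
\]
\end{lemma}

\begin{proof}
Take $k_i\to\infty$ and $h_i$ of norm one. Along a subsequence, $\norm{\cD h_i}_{Y_b}$ converges to some $D$, and $2^{bk_i}h_i^{(k_i)}$ converges on $M\times[0,3/4]$ to a solution of
\[
\partial_th=\Delta_Lh+\cL_{Z(Ph(0),t)}\og_t+F,\qquad|h|\le C\rho^a,\quad|F|\le CD\rho^a .
\]
By \eqref{eq:duhamel} and \eqref{eq:model}, the left-hand side of the claimed inequality converges to a number at most $CD$. So the inequality cannot fail along such a sequence.
\end{proof}

Set $V^a:=V_e$ and $V^{-a}:=V_+$, and let $P^b$ be the projection onto $V^b$. For $u\in V$, let $Eu:=4^{-k_0}(\phi_{k_0})_*E_0u$. Then $\Pi_{k_0}Eu=u$ and $|Eu|_b\le C2^{bk_0}|u|$.

\begin{proposition}\label{prop:linear}
There is $C$ such that the following hold for all sufficiently large $k_0$.
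\begin{enumerate}
\item On $[t_{k_0},t_m]$,
\[
\norm h_{X_0}\le C\Big(|h(t_{k_0})|_0+\norm{\cD h}_{Y_0}+\max_{k_0\le k\le m}|P_e\Pi_kh|\Big).
\]
\item For $b=\pm a$ and $u\in V^b$, on $[t_{k_0},t_m]$,
\[
\norm h_{X_b}+2^{bk_0}|u|\le C\Big(|h(t_{k_0})-Eu|_b+\norm{\cD h}_{Y_b}+2^{bm}|P^b\Pi_mh|\Big).
\]
\item For $b=\pm a$, on $[t_{k_0},1)$, the map $\mathbf L_b(h,u):=(\cD h,\ h(t_{k_0})-Eu)$ is an isomorphism $X_b\times V^b\to Y_b\times C^{2,\alpha}$, and (2) holds without its last term.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $y_k=2^{bk}\Pi_kh$. By Lemma \ref{lem:rec},
\[
y_{k+1}=2^b\mathbf Ay_k+e_k,\qquad|e_k|\le2\kappa\norm h_{X_b}+C\norm{\cD h}_{Y_b}.
\]
For $b=0$, we have $|P_gy_{k+1}|\le|e_k|$ and $|y_{k_0}|\le C|h(t_{k_0})|_0$. Inserting this in Lemma \ref{lem:apriori} and taking $\kappa$ small gives (1).

For $b=\pm a$, the symmetric operator $2^b\mathbf A$ has eigenvalues greater than $1$ on $V^b$, and in $[0,1)$ on its orthogonal complement. Summing the recursion backward on $V^b$ and forward on the complement gives
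\[
\max_k|y_k|\le C\big(|(1-P^b)y_{k_0}|+|P^by_m|+\max_k|e_k|\big).
\]
Moreover $|y_{k_0}-2^{bk_0}u|\le C|h(t_{k_0})-Eu|_b$. This controls $(1-P^b)y_{k_0}$. It also controls $2^{bk_0}|u|$, and hence $|h(t_{k_0})|_b$, in terms of $|y_{k_0}|$. Lemma \ref{lem:apriori} now gives (2) for small $\kappa$.

If $h\in X_b[t_{k_0},1)$, then $(y_k)$ is bounded, so the backward sum can start at infinity. This gives (2) without its last term, and $\mathbf L_b$ is injective. For surjectivity, fix $(F,h_1)$, and let $h_u$ solve $\cD h_u=F$ with $h_u(t_{k_0})=h_1+Eu$. The affine map $u\mapsto P^b\Pi_mh_u$ of $V^b$ has injective linear part by (2), so it has a zero $u_m$. By (2) again, the pairs $(h_{u_m},u_m)$ are uniformly bounded on $[t_{k_0},t_m]$. Any subsequential limit as $m\to\infty$ is a preimage of $(F,h_1)$.
\end{proof}

\section{The Stable Manifold}\label{sec:stable}

Fix $k_0$ as in Proposition \ref{prop:linear}. To a metric $G_0'$ near $G_0$, we associate the solution $g=G+h$ of
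\[
\partial_tg=-2\Ric_g+\cL_{W+\cZ[h]}\,g,\qquad g(0)=G_0',
\]
where $W$ is the DeTurck field with background $G$. As long as it exists, $g$ is the Ricci flow of $G_0'$ up to diffeomorphisms. The equation reads
\begin{equation}\label{eq:nonlin}
\cD h=\cN(h):=Q(h)+\cL_{\cZ[h]}h .
\end{equation}
The map $\cN$ is analytic from a ball of $X_a$ to $Y_a$. For $h,h'$ small in $X_0$,
\begin{equation}\label{eq:quad}
\norm{\cN(h)-\cN(h')}_{Y_b}\le C\big(\norm h_{X_0}+\norm{h'}_{X_0}\big)\norm{h-h'}_{X_b},
\end{equation}
with $C$ independent of $k_0$ and of the final time.

On $[0,t_{k_0}]$, \eqref{eq:nonlin} is the ordinary Ricci--DeTurck flow. By the implicit function theorem, $G_0'\mapsto h(t_{k_0})$ is analytic near $G_0$ in $C^{2,\alpha}$. Its differential at $G_0$ is the evolution operator $\mathbf U$ of $\partial_t-\Delta_L$. For $b=\pm a$, let $u_b(h_1)\in V^b$ be the second component of $\mathbf L_b^{-1}(0,h_1)$, and set $\ell_b:=u_b\circ\mathbf U$.

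\begin{lemma}\label{lem:trans}
The map $\ell_b$ sends smooth tensors onto $V^b$, and $\ell_b(G_0)\ne0$.
\end{lemma}

\begin{proof}
Suppose that a nonzero functional $\xi$ on $V^b$ annihilates the image. The distribution $\xi\circ u_b$ is nonzero, since $u_b(Eu)=-u$. The solution of the adjoint equation with this terminal value at $t_{k_0}$ is smooth on $[0,t_{k_0})$ and vanishes at $t=0$. It vanishes identically by backward uniqueness for linear parabolic equations \cite{LM60}, a contradiction.

Suppose that $\ell_b(G_0)=0$. Then the solution of $\cD h=0$ with $h(0)=G_0$ lies in $X_{-a}$. The tensor $G+2t\Ric$ solves $\partial_th=\Delta_Lh$, and
\[
(\partial_t-\Delta_L)\cL_XG=\cL_{\partial_tX-\Delta X-\Ric(X)}G .
\]
Solving $\partial_tX-\Delta X-\Ric(X)=\cZ[h]$ with $X(0)=0$, we get $h=G+2t\Ric+\cL_XG$.

At a spatial maximum of $\Scal_{G(t)}$, the first variation of scalar curvature in the direction $h$ is thus $-\Scal-t\,\partial_t\Scal$. After rescaling, these points subconverge to maxima of $\Scal_{\og}$, so $(1-t)^2\partial_t\Scal\to\max\Scal_{\og}>0$ there. But $h\in X_{-a}$ bounds the variation by $C(1-t)^{-1-a/2}$. This is a contradiction.
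\end{proof}

By Proposition \ref{prop:linear}(3) and the analytic implicit function theorem, for every small $h_1\in C^{2,\alpha}$ there is a unique small $(h',u)\in X_a\times V_e$, analytic in $h_1$, with
\begin{equation}\label{eq:ift}
\cD h'=\cN(h')\ \text{ on }[t_{k_0},1),\qquad h'(t_{k_0})=h_1+Eu .
\end{equation}
Taking $h_1=h(t_{k_0})$, we define $\Theta(G_0'):=u$. This map is analytic near $G_0$, with $\Theta(G_0)=0$ and $D\Theta(G_0)=\ell_a$.

\begin{proposition}\label{prop:leaf}
If $G_0'$ is smooth and $\Theta(G_0')=0$, then $G_0'\in\cS(M)$ and $T(G_0')=1$.
\end{proposition}

\begin{proof}
Here $h=h'$ is small in $X_a$. By Lemma \ref{lem:charts}(3), $h^{(k)}\to0$ in $C^2_{\rm loc}$, uniformly for $t\in[0,3/4]$. Also $|\Rm_{G+h}|\le Cr^{-2}$, so Lemma \ref{lem:charts}(4) excludes secondary blowup.
\end{proof}

\section{Geometric Convergence Prevents an Exit}\label{sec:exit}

We say that $G_0'$ \emph{stays in the $\eta$-box} if $h$ exists on $[0,1)$ and $\norm h_{X_0[t_{k_0},1)}\le\eta$. Otherwise it \emph{exits}.

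\subsection{The limit at an exit}

\begin{lemma}\label{lem:exit}
Let $\eta$ be small, and let $G_0^i\to G_0$ be metrics that exit the $\eta$-box. Then there are $j_i\to\infty$ such that
\[
\norm{h_i}_{X_0[t_{k_0},t_{j_i}]}\le C\eta,\qquad|P_e\Pi_{j_i}h_i|\ge c\eta ,
\]
with $c,C$ independent of $\eta$. A subsequence of $(G+h_i)^{(j_i)}$ converges locally smoothly on $M\times(-\infty,0]$ to a family $g_\infty(t)$, and $g_\infty(0)$ is not isometric to $\og$.
\end{lemma}

\begin{proof}
If $\norm h_{X_0}\le\eta$ up to time $t_{m-1}$, then $h$ continues to $t_m$ with norm at most $C\eta$. This follows from \eqref{eq:crude}, Schauder estimates, \eqref{eq:quad} and the contraction principle. So there is a first $m_i$ with $\eta<\norm{h_i}_{X_0[t_{k_0},t_{m_i}]}\le C\eta$.

Since $h_i(t_{k_0})\to0$ and $\norm{\cD h_i}_{Y_0}\le C\eta^2$, Proposition \ref{prop:linear}(1) gives $j_i\le m_i$ with $|P_e\Pi_{j_i}h_i|\ge c\eta$. As $h_i\to0$ on compact time intervals, $j_i\to\infty$. Parabolic regularity gives the limit. The tensor $g_\infty(0)-\og$ has $C^2$ norm at most $C\eta$, and its projection to $V_e$ has norm at least $c\eta$. We conclude by Lemma \ref{lem:slice}.
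\end{proof}

\subsection{Trapped flows cannot exit}
Let $\cT(\delta,t_*)$ be the set of metrics whose flow $G'$ exists on $[0,1)$ and has, for each $t\in[t_*,1)$, an embedding $\phi\colon M_{1/\delta}\to N$ with $\norm{(1-t)^{-1}\phi^*G'(t)-\og}_{C^2}\le\delta$.

\begin{proposition}\label{prop:trap}
For every small $\eta$ there is $\delta>0$ such that, for each $t_*<1$, all metrics of $\cT(\delta,t_*)$ close enough to $G_0$ stay in the $\eta$-box.
\end{proposition}

\begin{proof}
Otherwise there are $\delta_i\to0$, times $t_{*,i}$, and exiting metrics $G_0^i\in\cT(\delta_i,t_{*,i})$, as close to $G_0$ as we wish. Choose them so that $G_0^i\to G_0$ and $\norm{h_i}_{X_0}\le1/i$ up to time $t_{*,i}$. In Lemma \ref{lem:exit} we then have $t_{j_i}>t_{*,i}$ for large $i$. Hence there are embeddings $\phi_i'$ with $4^{j_i}(\phi_i')^*(G+h_i)(t_{j_i})\to\og$ in $C^2_{\rm loc}$.

Since $|\Rm_{G+h_i}|\le Cr^{-2}$, Lemma \ref{lem:charts}(4) places $\phi_i'(\mathbf o)$ in $\phi_{j_i}(M_l)$ for a fixed $l$. By Lemma \ref{lem:isom}, $\phi_{j_i}^{-1}\circ\phi_i'$ subconverges to an isometry from $\og$ to $g_\infty(0)$. This contradicts Lemma \ref{lem:exit}.
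\end{proof}

\subsection{A flow that exits cannot return}

\begin{proposition}\label{prop:noreturn}
Let $M$ be connected with $\nu=0$, and let $\eta$ be small. Every $G_0'\in\cS(M)$ with $T(G_0')=1$ that is close enough to $G_0$ stays in the $\eta$-box.
\end{proposition}

\begin{proof}
Suppose that such metrics $G^i_0\to G_0$ exit, and let $g_\infty$ be given by Lemma \ref{lem:exit}.

\textbf{Step 1: the limit comes out of $\og$.} Let $(h_i',u_i)$ solve \eqref{eq:ift} with $h_1=h_i(t_{k_0})$. Then $h_i'\to0$ in $X_a$, and $u_i\in V_e=V^{-a}$. Proposition \ref{prop:linear}(2) and \eqref{eq:quad} give, on $[t_{k_0},t_{j_i}]$,
\[
\norm{h_i'-h_i}_{X_{-a}}\le C\eta\norm{h_i'-h_i}_{X_{-a}}+C\eta\,2^{-aj_i}.
\]
Absorb the first term and pass to the limit. We obtain
\begin{equation}\label{eq:back}
\norm{(1-t)^{-1}(\Psi_t^{-1})^*g_\infty(t)-\og}_{C^2(M)}\le C(1-t)^{-a/2}\qquad(t\le0).
\end{equation}

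\textbf{Step 2: localizing the entropy.} For $\int w^2=1$, write Perelman's functional at scale $s$ as
\[
\cW(g,w,s)=\int\Big(s\big(4|\nabla w|^2+\Scal\,w^2\big)-w^2\log w^2\Big)-n-\tfrac n2\log(4\pi s).
\]
Let $\mu(\Omega,g,s)$ be its infimum over $w$ compactly supported in $\Omega$. The number $\mu_*:=\mu(M,\og,1)$ is finite, and it is negative because the shrinker is not flat \cite{CN09,Yok12}.

Let $\sum\chi_q^2=1$, with $\chi_q$ supported in $\Omega_q$, and put $m_q=\int\chi_q^2w^2$. We have the usual localization identity $\sum|\nabla(\chi_qw)|^2=|\nabla w|^2+w^2\sum|\nabla\chi_q|^2$. By Jensen's inequality, $\int w^2\chi_q^2\log\chi_q^2\ge m_q\log m_q$. Therefore
\[
\cW(g,w,s)\ge\sum_qm_q\,\mu(\Omega_q,g,s)-4s\sup\sum_q|\nabla\chi_q|^2 .
\]

Apply this with $g=(G+h)(t_k)$, where $|h(t_k)|_0\le C\eta$, and $s=4^{-k}$. Take $\Omega_0=\phi_k(M_l)$, and let the other $\Omega_q$ be balls of radius $\Lambda2^{-k}$, with bounded overlap, covering the complement of $\phi_k(M_{l/2})$. The last term is $O(\Lambda^{-2})$. By Lemma \ref{lem:charts}(2) and (4), the rescaled balls are as close to Euclidean in $C^2$ as we wish once $l$ and $k$ are large. By the Euclidean logarithmic Sobolev inequality, for each $\kappa>0$ there is then $l$ such that, for large $k$,
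\begin{equation}\label{eq:ims}
\cW(g,w,4^{-k})\ge m_0\,\mu\big(\phi_k(M_l),g,4^{-k}\big)-\kappa,\qquad0\le m_0\le\int_{\phi_k(M_l)}w^2 .
\end{equation}

\textbf{Step 3: the limit is a shrinker.} With $h=0$, \eqref{eq:ims} gives $\liminf_k\mu(N,G(t_k),4^{-k})\ge\mu_*$. The function $\mu_i(t):=\mu(N,G^i(t),1-t)$ is nondecreasing \cite{Per02}. It is at most $\mu_*$, because $G_0^i\in\cS(M)$ lets us transplant test functions from $M$ as $t\to1$. For fixed $t$, it converges to $\mu(N,G(t),1-t)$. Hence
\begin{equation}\label{eq:pinch}
\mu_i(t_{j_i})-\mu_i(t_{j_i-m})\to0\qquad\text{for every }m .
\end{equation}

Let $w_i$ be a minimizer for $\mu_i(t_{j_i})$, and use \eqref{eq:ims} with $\kappa=|\mu_*|/2$. The left-hand side is at most $\mu_*$, and the entropy on the right is bounded below. So $w_i^2$ has mass at least $c>0$ in $\phi_{j_i}(M_l)$.

Evolve $w_i^2$ backward by the conjugate heat equation. The solutions have total mass one. Testing against a cutoff shows that they keep a definite mass in $\phi_{j_i}(M_{l+1})$ for a definite rescaled time. By local estimates and the Harnack inequality, their rescalings subconverge on $M\times(-\infty,0)$ to a positive function $e^{-f_\infty}$. Perelman's monotonicity formula and \eqref{eq:pinch} give
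\[
\Ric_{g_\infty}+\nabla^2f_\infty=\frac{g_\infty}{2(1-t)} .
\]

Up to diffeomorphisms, $g_\infty$ is a complete Ricci flow of bounded curvature. By uniqueness \cite{CZ06} it is self-similar, so each metric $(1-t)^{-1}(\Psi_t^{-1})^*g_\infty(t)$ is isometric to $g_\infty(0)$. By \eqref{eq:back}, as $t\to-\infty$ the isometries from $g_\infty(0)$ send $\mathbf o$, where its curvature is nonzero, into a fixed compact set. Lemma \ref{lem:isom} makes $g_\infty(0)$ isometric to $\og$, contradicting Lemma \ref{lem:exit}.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}

The set $\cS(M)$ is invariant under scaling, and $T(\lambda G_0)=\lambda T(G_0)$. We may thus work near a metric $G_0$ with $T(G_0)=1$.

\begin{proof}[Proof of (1)]
By Lemma \ref{lem:trans}, the analytic map $(G_0',T')\mapsto\Theta(G_0'/T')\in V_e$ is a submersion near $(G_0,1)$. Its derivative in $T'$ at that point is $-\ell_a(G_0)\ne0$. Of its $d+\nu+1$ scalar equations, one therefore determines $T'$ as an analytic function of $G_0'$. The others define an analytic submanifold $\Sigma(G_0)$ of codimension $d+\nu$. By Proposition \ref{prop:leaf}, it lies in $\cS(M)$, and $T'$ is the singular time.
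\end{proof}

\begin{proof}[Proof of (2)]
\textbf{Step 1: a cone condition.} Let $G_0'$ and $G_0''$ stay in the $\eta$-box, and let $\tilde h\in X_0\subset X_{-a}$ be the difference of their solutions. By \eqref{eq:quad}, $\norm{\cD\tilde h}_{Y_{-a}}\le C\eta\norm{\tilde h}_{X_{-a}}$. We have $(\tilde h,0)=\mathbf L_{-a}^{-1}(\cD\tilde h,\tilde h(t_{k_0}))$. The two components of this identity give
\[
\norm{\tilde h}_{X_{-a}}\le C\norm{\tilde h(t_{k_0})},\qquad|u_{-a}(\tilde h(t_{k_0}))|\le C\eta\norm{\tilde h(t_{k_0})},
\]
where $\norm\cdot$ is the $C^{2,\alpha}$ norm. Given $\kappa>0$, take $\eta$ small and apply Proposition \ref{prop:trap}. We obtain $\delta>0$ and, for each $t_*$, a neighborhood $\cO$ of $G_0$ of radius at most $\kappa$ such that
\[
|\ell_{-a}(G_0'-G_0'')|\le\kappa\norm{G_0'-G_0''}\qquad\text{for }G_0',G_0''\in\cO\cap\cT(\delta,t_*).
\]

\textbf{Step 2: restoring the scale.} Let $x=\lambda'G_0'$ and $y=\lambda''G_0''$, with $\lambda',\lambda''\in J:=(1-\kappa,1+\kappa)$. Put $D=|\lambda'-\lambda''|+\norm{G_0'-G_0''}$. Then
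\begin{align*}
x-y&=(\lambda'-\lambda'')G_0+(G_0'-G_0'')+O(\kappa D),\\
\ell_{-a}(x-y)&=(\lambda'-\lambda'')\ell_{-a}(G_0)+O(\kappa D).
\end{align*}
Since $\ell_{-a}(G_0)\ne0$, it follows that $D\le C\norm{x-y}$ for small $\kappa$. Let $\bar\ell$ be $\ell_{-a}$ modulo $\ell_{-a}(G_0)$. It has rank $d$ on smooth tensors, and $|\bar\ell(x-y)|\le C\kappa\norm{x-y}$. Fix $\kappa$ small. Then $J\cdot(\cO\cap\cT(\delta,t_*))$ is the graph of a Lipschitz map on a subset of $\ker\bar\ell$, which we extend to all of $\ker\bar\ell$. Countably many dilates of this graph cover $\RR_+\cdot(\cO\cap\cT(\delta,t_*))$.

\textbf{Step 3: countability.} A conical shrinker is the interior of a compact manifold, so there are countably many diffeomorphism types. For each type, fix a countable exhaustion by compact domains $K$, and a countable base for the $C^2$ topology on the metrics of each $K$.

Consider a shrinker $(M,\og)$ of index $d$ and $G_0\in\cS(M)$ with $T(G_0)=1$, and let $\delta$ be as in Step 1. Choose $K\supset M_{1/\delta}$, and a basic set $\mathcal B\ni\og|_K$ whose members are all $\delta$-close to $\og$. Choose a rational $t_*$ such that, for $t\ge t_*$, some embedding of $K$ pulls $(1-t)^{-1}G(t)$ back into $\mathcal B$.

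There are countably many labels $(K,\mathcal B,t_*)$. Every metric with the same label as $G_0$ lies in the set $\cT(\delta,t_*)$ defined by $(M,\og)$, even if its own singularity model is different. By the Lindel\"of property, the metrics with a given label are covered by countably many of their sets $\cO\cap\cT(\delta,t_*)$. Step 2 finishes the proof.
\end{proof}

\begin{proof}[Proof of (3) and (4)]
Let $\nu=0$, and let $G_0'$ be near $G_0$ and stay in the $\eta$-box. Let $(h',u)$ solve \eqref{eq:ift}, so that $u=\Theta(G_0')\in V^{-a}$. Then $\mathbf L_{-a}(h'-h,u)=(\cN(h')-\cN(h),0)$, and \eqref{eq:quad} gives
\[
\norm{h'-h}_{X_{-a}}+|u|\le C\eta\norm{h'-h}_{X_{-a}}.
\]
For small $\eta$, this forces $\Theta(G_0')=0$. By Proposition \ref{prop:trap}, we get $J\cdot(\cO\cap\cT(\delta,t_*))\subset\Sigma(G_0)$ for suitably small $\delta$, $\cO$ and $J$. The covering argument above proves (3).

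If $M$ is also connected, Propositions \ref{prop:leaf} and \ref{prop:noreturn} show that, near $(G_0,1)$,
\[
\{(G_0',T(G_0')):G_0'\in\cS(M)\}=\{(G_0',T'):\Theta(G_0'/T')=0\}.
\]
By the proof of (1), this is an analytic submanifold of codimension $d+1$ that projects diffeomorphically onto $\Sigma(G_0)$. This proves (4).
\end{proof}

\section{Proofs of the Other Results}

\begin{proof}[Proof of Corollary \ref{cor:open}]
Let $G_0\in\cS(M)$ have singular time $T$. In Theorem \ref{thm:A}, fix $\delta=1/10$ and a large $\Gamma$. For $t_1$ near $T$, the metric $(T-t_1)^{-1}G(t_1)$ satisfies \eqref{eq:hyp} with $\epsilon/2$. Outside $\iota(M_\Gamma)$ it is noncollapsed and has curvature at most $C\Gamma^{-2}$, with constants independent of $\Gamma$.

Apply Proposition \ref{prop:gauge} with $\Omega=Y=N$ and $\beta=G|_{[0,t_1]}$. By the interior estimates, the flow of any metric sufficiently $C^0$-close to $G_0$ exists beyond $t_1$, and at that time it is as $C^2$-close to $G(t_1)$ as we wish, up to a diffeomorphism. Restart it at $t_1$ and rescale. Theorem \ref{thm:A} applies. If $\Gamma$ was chosen large enough, pseudolocality bounds the curvature outside $U$ for all rescaled times less than $2$. Hence $T_G=T_*$, and the metric belongs to $\cS(M)$.
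\end{proof}

Theorem \ref{thm:C} requires singular flows to exist. This is Stolarski's theorem \cite{Sto26}. We derive it in the form needed here.

\begin{lemma}\label{lem:exist}
If $l$ is large and $\overline{M_{3l}}$ embeds in the closed manifold $N^n$, for instance in its double, then $\cS(M)\ne\emptyset$.
\end{lemma}

\begin{proof}
By \eqref{eq:rho}, $\og_t$ extends smoothly to $t=1$ outside $M_l$. Choose metrics $G(t)$ on $N$ that equal $\og_t$ on $M_{2l}$ and are smooth up to $t=1$ outside $M_l$. Let $S=\partial_tG+2\Ric_G$. Replacing $G$ by $G+(1-t)S(1)$ for $t$ near $1$, we may assume that $S(1)=0$.

The conclusions of Lemma \ref{lem:charts} hold with $\phi_k=\Psi_{t_k}^{-1}$ and with $r$ a smooth positive extension of $\rho_t|_{M_{2l}}$. So Proposition \ref{prop:linear} and \eqref{eq:quad} hold, uniformly in $k_0$. The equation for $g=G+h$ now reads $\cD h=\cN(h)-S$. The tensor $S$ is smooth, vanishes at $t=1$, and is supported where $r\ge c$. Hence $\norm S_{Y_a[t_{k_0},1)}\to0$ as $k_0\to\infty$. The contraction principle gives a small solution $h\in X_a$ with $h(t_{k_0})=Eu$ for some $u\in V_e$. As in Proposition \ref{prop:leaf}, the smooth metric $g(t_{k_0})$ lies in $\cS(M)$.
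\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We use the $C^\infty$ topology. Fix $N$ and $d$, and consider the countably many graphs of Theorem \ref{thm:B}(2). Suppose that $M$ has index $d$ and that $\cS(M)$ contains a submanifold $\Sigma$ of codimension $d$. The graphs are closed, so by Baire's theorem an open piece of $\Sigma$ lies in one of them, say $\mathcal G$.

Projecting this piece to the base of $\mathcal G$ gives a continuous injection from an open subset of one subspace of codimension $d$ into another. It differs from a linear isomorphism by a map with values in a finite-dimensional space. By invariance of domain, which holds for such maps, it is open. Thus $\cS(M)$ contains a nonempty open subset of the separable space $\mathcal G$.

The sets $\cS(M)$ of nonisometric shrinkers are disjoint, and there are countably many choices of $N$, $d$ and $\mathcal G$. So only countably many conical shrinkers $M$ have the property that, on some $N$, the set $\cS(M)$ contains a submanifold whose codimension is the index of $M$. By Lemma \ref{lem:exist}, it remains to find uncountably many connected conical shrinkers of dimension $8$.

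Let $B$ be a Fano K\"ahler--Einstein manifold with $K_B^{-1}=H^p$, and let $0<k<p$. By \cite{DW11,FW11}, Calabi's ansatz gives a complete asymptotically conical shrinker on the total space of $H^{-k}$. Its potential is minimal exactly on the zero section, which carries a multiple of the K\"ahler--Einstein metric. Take $B$ to be a smooth cubic threefold, so that $p=2$ and $k=1$. All such $B$ are K\"ahler--Einstein \cite{LX19}.

An isometry between two of these shrinkers preserves the potentials, so it induces a homothety between the cubics. Since $b_2(B)=1$, every parallel $2$-form on $B$ is a multiple of the K\"ahler form. The homothety is therefore holomorphic or antiholomorphic. Cubic threefolds have a ten-dimensional moduli space, so we obtain uncountably many nonisometric shrinkers.
\end{proof}

\appendix

\section{Constant Dependence}

For Theorem \ref{thm:A}, the numbers $a$, $A$ and $C_1,\dots,C_4$ depend only on $M$. They determine $\theta$, and hence $\sigma$. Next come the constants of Proposition \ref{prop:gauge} on $[0,1-\theta]$, and then $\epsilon_*$. Given $\delta$, we choose $\Gamma$, $t_0$ and $\epsilon$, in this order.

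For Theorem \ref{thm:B}, the flow $G$ determines $k_1$, $r$ and the constant of Lemma \ref{lem:apriori}. These fix the value of $\kappa$ used in Lemma \ref{lem:rec}, and then $k_0$. With $k_0$ fixed, we choose $\eta$ and then $\delta$. The neighborhood $\cO$ comes last and is the only choice that depends on $t_*$.

\section{Pseudolocality and Interior Estimates}\label{app:pseudo}

\begin{proposition}[\cite{Per02,Lu10}]
Given $n$ and $v>0$, there is $\epsilon_{\rm ps}>0$ with the following property. Let $G$ be an admissible flow with $|\Rm_{G(0)}|\le r_0^{-2}$ on $B_{G(0)}(p,r_0)$, and suppose that this ball has volume at least $vr_0^n$. Then $|\Rm_{G(t)}|\le(\epsilon_{\rm ps}r_0)^{-2}$ on $B_{G(t)}(p,\epsilon_{\rm ps}r_0)$ for $t<\min\{T_G,(\epsilon_{\rm ps}r_0)^2\}$.
\end{proposition}

\begin{proposition}[{\cite{Sim02}, \cite[Propositions C.3 and C.4]{Sto26}}]
Let $h$ solve \eqref{eq:rdt} on a backward parabolic cylinder of radius $r$, on which the background has bounded geometry at scale $r$. If $\sup|h|$ is small enough, then $r^j|\nabla^jh|\le C\sup|h|$ for $j\le10$ on the cylinder of half the radius. If instead the cylinder is cut off at $t=0$, and $\sup|h|+\norm{h(0)}_{C^3}$ is small enough, then the parabolic $C^{2,\alpha}$ norm of $h$ on the smaller cylinder is at most $C(\sup|h|+\norm{h(0)}_{C^3})$. All norms here are scale-invariant.
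\end{proposition}

\end{document}
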